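\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\nn}{\mathbf n}
\newcommand{\av}{\mathbf a}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\step}[1]{\par\smallskip\emph{#1.}}

\begin{document}

\title{Beck's discrepancy bound for convex bodies is nearly sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a planar convex body whose similar copies have discrepancy
$\Omega\bigl(N^{1/4}\sqrt{\log N}/(\log\log N)^3\bigr)$ for every set of $N$
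points in the torus. The previous lower bound was $\Omega(N^{1/4})$. Thus the
power of the logarithm in Beck's upper bound $O(N^{1/4}\sqrt{\log N})$ is optimal.
\end{abstract}

\maketitle

\section{Main results}

Let $K\subset\R^2$ be a convex body of diameter less than $1$. A \emph{copy} of
$K$ is obtained by rotating it, translating it, and dilating it by a ratio in
$(0,1]$. We place $N$ points in the torus $\R^2/\Z^2$ and ask that each copy
receive its share of them. The least possible error is the \emph{Lebesgue
discrepancy}:
\[
D_K(N):=\inf_{\#X=N}\ \sup_{K'}\ \bigl|\#(X\cap K')-N\operatorname{area}(K')\bigr|,
\]
where $K'$ runs over the copies of $K$. For every $K$,
\begin{equation}\label{eq:beck}
c_K\,N^{1/4}\le D_K(N)\le C\,N^{1/4}\sqrt{\log N}.
\end{equation}
These bounds are due to Beck \cite{Beck,BeckChen}; Montgomery \cite{Mont} found the
lower bound independently. We show that the logarithm in \eqref{eq:beck} is needed.

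\begin{theorem}\label{thm:main}
There are a convex body $K\subset\R^2$ and a constant $c>0$ such that:
\[
D_K(N)\ge c\,N^{1/4}\,\frac{\sqrt{\log N}}{(\log\log N)^{3}}
\qquad\text{for all sufficiently large }N.
\]
\end{theorem}

Smirnov \cite{Smirnov} recently removed the factor $\sqrt{\log N}$ from the
combinatorial discrepancy of triangles. By transference, $D_K(N)=O(N^{1/4})$ for
each polygon $K$. So polygons lie at the lower end of \eqref{eq:beck}, and our body
lies at the upper end, up to a power of $\log\log N$. We know of no earlier $K$ for
which $D_K(N)/N^{1/4}$ was shown to be unbounded. Our body has countably many sides.
The theorem does not decide the case of the disc.
\smallskip

Theorem~\ref{thm:main} comes from an inequality for measures. Fix a radial Schwartz
function $\Phi$ with $\widehat\Phi=1$ on $\{|\xi|\le1/4\}$ and $\widehat\Phi=0$ on
$\{|\xi|\ge1/2\}$. Set $\Phi_R(x):=R^2\Phi(Rx)$. For a $\Z^2$-periodic signed measure
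$\nu$, set $D(\nu):=\sup_{K'}|\nu(K')|$.

\begin{theorem}\label{thm:measure}
There is a convex body $K$ such that, for every periodic signed measure $\nu$ and
every sufficiently large power of two $R$:
\[
\|\nu*(\Phi_R-\Phi_{R/2})\|_{L^1(\R^2/\Z^2)}
\le C\,R^{3/2}\,\frac{(\log\log R)^3}{\sqrt{\log R}}\,D(\nu).
\]
\end{theorem}

The classical $L^2$ method gives the bound $CR^{3/2}D(\nu)$. To gain on it, we test
$\nu$ on thin rectangles and ask where the resulting energy sits
(\S\,\ref{sec:flux}). Energy that is spread out is caught by one polygon, whose
rotations change almost $\log R$ parts of its boundary independently
(\S\,\ref{sec:polygon} and \S\,\ref{sec:light}). Energy that is concentrated is caught
by short convex arcs, unless it lives on a set of small area (\S\,\ref{sec:pairs} and
\S\,\ref{sec:heavy}). Such a set contributes little to the $L^1$ norm. Both theorems
are deduced in \S\,\ref{sec:end}.
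\smallskip

Let us place this among earlier results. The books \cite{BeckChen,Mat} give the
background. Suitable point sets have root mean square discrepancy $O(N^{1/4})$ over
the copies of $K$ \cite{BeckChen2}, so averaging squares cannot prove
Theorem~\ref{thm:main}. When rotations are forbidden, the mean square depends strongly
on $K$; see Brandolini and Travaglini \cite{BT} and Beretti \cite{Beretti}. For
axis-parallel rectangles, Schmidt \cite{Schmidt} showed that the supremum exceeds the
optimal root mean square by $\sqrt{\log N}$. For the combinatorial discrepancy of
boxes, a missing factor $\sqrt{\log N}$ was recently supplied by Wei \cite{Wei} and
Wengiel \cite{Wengiel}.
\smallskip

We borrow several tools. The use of overlapping Fourier supports in fourth moments
goes back to Fefferman \cite{Feff} and C\'ordoba \cite{Cordoba}.
Lemma~\ref{lem:sample} is a form of the Alon--Roichman theorem \cite{AR}, with the
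proof of Landau and Russell \cite{LR}. Proposition~\ref{prop:pairs} ends with a mean
porosity argument in the manner of Koskela and Rohde \cite{KR}. We combine it with
the labeling of Erd\H{o}s and Szekeres \cite{ES}.

\section{Flux through arcs}\label{sec:flux}

We write $A\lesssim B$ for $A\le CB$ with an absolute constant $C$. Norms on a torus
are taken with respect to the uniform probability measure. Angles between directions
are measured modulo $\pi$.

\step{Parameters}
A \emph{level} is a power of two $k\ge k_0$. For each level, set:
\[
p:=\lceil k\log k\rceil,\qquad n:=k^{C_1},\qquad q:=n^6,\qquad m:=q^{10p}.
\]
Let $J$ be an odd integer in $[\log^2k,\,2\log^2k]$. A large power of two $R$
\emph{belongs} to the largest level with $m^{C_2}\le R$. The integers $C_1\ge10$,
$C_2$, $k_0$ are large constants, chosen in this order. Thus:
\begin{equation}\label{eq:k}
k\asymp\frac{\log R}{(\log\log R)^2},\qquad J\asymp(\log\log R)^2 .
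\end{equation}
At most $k^2$ values of $R$ belong to level $k$. A quantity is \emph{negligible} if it
is at most $m^{C}R^{-c}$ in absolute value, where $C,c>0$ do not depend on $C_2$. By
the choice of $C_2$, it is then smaller than any power of $1/m$ that we need.

\step{The body}
An \emph{arc} is a polygonal path that turns left; its normal $\nn$ points to the
right. We build $K$ from a countable list of arcs. Each listed arc has an
\emph{allowance}, which is a positive number at least equal to its total turn. The
list starts with a segment of length $1/10$ and allowance $1/100$. Level $k$
contributes:
\begin{itemize}
\item the segment $I:=[-\frac1{2m},\frac1{2m}]\times\{0\}$, with allowance $1/m$;
\item two arcs of length at most $4\pi/J$ and allowance $2\pi/J$, defined in
\S\,\ref{sec:polygon};
\item for each of its $R$, at most $q^{2p}$ arcs of length at most $4n/m$ and
allowance $4n/m$, defined in \S\,\ref{sec:heavy}.
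\end{itemize}
None of these depends on $\nu$. The lengths and allowances of level $k$ add up to
$O(1/\log^2k)$. For large $k_0$, their sum over all levels is below $1/100$.

Rotate the listed arcs so that their normals occupy successive subintervals of
$[0,1/10]$. On both sides of each subinterval, leave a gap equal to the allowance.
Join the arcs end to end. Close the resulting curve by two segments with normals at
angles $2\pi/3$ and $4\pi/3$. This curve bounds $K$.

\step{Flux}
Fix $\nu$ and $R$. By homogeneity, assume $D(\nu)\le1/J$. Set:
\[
f:=\nu*(\Phi_R-\Phi_{R/2}),\qquad
\Fl(\Gamma):=\int_\Gamma\langle\nabla\Delta^{-1}f,\nn\rangle\,ds .
\]
The frequencies of $f$ satisfy $R/8\le|\xi|\le R/2$. By the divergence theorem,
\begin{equation}\label{eq:closed}
|\Fl(\partial K')|=\Bigl|\int_{K'}f\Bigr|\lesssim\frac1J
\qquad\text{for every copy }K'.
\end{equation}
By \eqref{eq:k}, Theorem~\ref{thm:measure} amounts to:
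\begin{equation}\label{eq:goal}
\|f\|_1\lesssim R^{3/2}/\sqrt k .
\end{equation}
Write $\Fl_\Gamma(x):=\Fl(x+\Gamma)$.

\begin{lemma}\label{lem:flux}
We have $\|f\|_2\lesssim R^{3/2}$. Moreover:
\begin{enumerate}
\item[(a)] If $\Gamma$ is a segment of length $l\le1$, then
$\|\Fl_\Gamma\|_2\lesssim\sqrt l$.
\item[(b)] If $\Gamma$ is a convex curve, the frequencies at angle at least $\alpha$
from all its normals contribute $O(R^{-1/2}/\alpha)$ to $\|\Fl_\Gamma\|_2$.
\item[(c)] If $\Gamma$ is a copy of a listed arc of level $k$, then
$\Fl_\Gamma=F_1+F_2$, where $\|F_1\|_\infty\lesssim1/J$ and $\|F_2\|_2$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier coefficients of $\Fl_\Gamma$ are $\widehat f(\xi)\mu_\Gamma(\xi)$, where:
\[
\mu_\Gamma(\xi)=\frac1{2\pi i|\xi|^2}\int_\Gamma\langle\xi,\nn\rangle\,
e^{2\pi i\langle\xi,y\rangle}\,ds .
\]
If $\beta$ is the angle from $\xi$ to $\nn$, then
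$\langle\xi,\nn\rangle\,ds=\pm\cot\beta\,d\langle\xi,y\rangle$. In the situation of
(b), $\cot\beta$ has supremum and total variation $O(1/\alpha)$. Integration by parts
gives:
\begin{equation}\label{eq:parts}
|\mu_\Gamma(\xi)|\lesssim R^{-2}/\alpha .
\end{equation}
Suppose $\xi$ is within angle $1/R$ of the normal to the side of $K$ of length $1/10$.
That side contributes $\gtrsim1/R$ to $|\mu_{\partial K}(\xi)|$. The rest contributes
$O(R^{-2})$, by \eqref{eq:parts}. Rotate $K$ and apply Parseval's identity to
\eqref{eq:closed}. We find that $\sum|\widehat f(\xi)|^2\lesssim R^2$ in every sector
of angle $1/R$. This gives the bound for $\|f\|_2$, and then (b). For a segment we
also have $|\mu_\Gamma|\lesssim l/R$. Summing over the sectors proves (a):
\[
\|\Fl_\Gamma\|_2^2\lesssim l^2+\sum_{j\ge1}\min(l,1/j)^2\lesssim l .
\]

For (c), let $\alpha\ge1/m$ be the allowance, and let $\Gamma\subset\partial K'$. Take
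a smooth even Fourier multiplier supported where $|\xi|\asymp R$. Let it equal $1$ at
the frequencies of $f$ within angle $\alpha/3$ of the normals of $\Gamma$, and vanish
beyond angle $2\alpha/3$. It can be adapted to two $R\times\alpha R$ rectangles, so its
kernel has $L^1$ norm $O(1)$. Apply it to $\Fl_{\partial K'}$ to get $F_1$. Now
\eqref{eq:closed} bounds $F_1$. Part (b), for $\Gamma$ and for
$\partial K'\setminus\Gamma$, bounds $F_2$.
\end{proof}

\step{A change of scale}
In Lemma~\ref{lem:crowd} we select a number $t\in[1/4,1/2]$. We then enlarge the plane
by $1/t$, keeping the values of the fluxes. Outside that lemma, we always work in the
enlarged plane. There the torus has side $1/t\in[2,4]$, and the frequencies of $f$
satisfy $R/32\le|\xi|\le R/4$. Lemma~\ref{lem:flux} holds with dilations up to $2$,
and \eqref{eq:goal} changes only by a constant.

\step{Flags}
Write $(z,\theta)$ for the rigid motion that rotates by $\theta$ and then translates
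by $z$. A \emph{flag} is a motion $g=(x,\theta)$ with $x$ taken in the torus. Let $G$
be the space of flags, with the uniform probability measure. Multiplication by a motion
on the right preserves this measure. Let $\tau$ be the translation by $(0,1/R)$. Set:
\[
e(g):=\Fl(gI),\qquad d(g):=e(g\tau)-e(g\tau^{-1}).
\]
Up to its short sides, $d(g)$ is a flux through a thin rectangle. It is unchanged when
$\theta$ increases by $\pi$. Let $\tilde d$ be $d$ truncated to $[-1,1]$. By
Lemma~\ref{lem:flux},
\begin{equation}\label{eq:energy}
m\,\E\,e^2+m\,\E\,d^2\lesssim1,\qquad \|d-\tilde d\|_2\ \text{is negligible}.
\end{equation}
For $\delta>0$, set:
\[
B(\delta):=\{(z,\theta):\ |z_1|\le\delta,\ |z_2|\le\delta^2,\ |\theta|\le\delta\}.
\]

\step{Sampling}
Call a function $\phi$ on $G$ \emph{tame} if $|\phi|\lesssim1$ and
$\|\phi(\cdot\,y)-\phi\|_2\lesssim R^{10}|y|^{1/2}$ for all motions $y$. Here $|y|$ is
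the distance from $y$ to the identity. The function $\tilde d$ is tame, since its
Lipschitz constant is $O(R^3)$. So is the indicator of a union of $m^{O(1)}$ rectangular
boxes. Tameness survives products, composition with $1$-Lipschitz functions, and
averaging over bounded right translations. This covers all uses of the next lemma.

\begin{lemma}\label{lem:sample}
Let $y_1,\dots,y_{q'}$, with $q'\ge q$, be independent copies of a random motion $y$
whose translation part has length at most $3$. With probability at least $1-R^{-10}$,
for every $t$ and every tame $\phi$:
\[
\Bigl\|\frac1{q'}\sum_s\phi(\cdot\,y_s)-\E_y\,\phi(\cdot\,y)\Bigr\|_2
\lesssim\frac k{\sqrt q}\,\|\phi\|_2+\frac1R .
\]
\end{lemma}

\begin{proof}
We use the matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp}, applied to
self-adjoint dilations. It says that the mean of $q'$ independent contractions of an
$M$-dimensional Hilbert space is within $\lambda$ of its expectation in operator norm,
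except with probability $2M\exp(-q'\lambda^2/32)$.

Cut the set of motions with $|z_1|,|z_2|\le20$ into cubes of side about $R^{-30}$. Let
$\mathsf P$ be the orthogonal projection onto the span of their indicators. Its rank is
$O(R^{90})$. Let $U_y$ be right translation. Apply the inequality to
$\mathsf PU_{y_s}\mathsf P$ with $\lambda=k/\sqrt q$. By \eqref{eq:k}, the failure
probability is below $R^{-10}$. If $\phi$ is tame and extended periodically, then
$U_y\phi$ and $\mathsf PU_y\mathsf P\phi$ differ by $O(1/R)$ in $L^2$ of a fundamental
domain.
\end{proof}

\section{Pointed lines with no convex pair}\label{sec:pairs}

This section is independent of the others. A triple $u=(x_u,y_u,s_u)$ has a
\emph{point} $(x_u,y_u)$ and a \emph{line} $\lambda_u(x):=y_u+s_u(x-x_u)$. We view the
line as the element $(\lambda_u(0),s_u)$ of $\R^2$. Triples $u,v$ form an
\emph{$\e$-convex pair} if:
\[
|x_u-x_v|\ge\e,\qquad y_v-\lambda_u(x_v)\ge\e,\qquad y_u-\lambda_v(x_u)\ge\e .
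\]
They form an \emph{$\e$-concave pair} if $|x_u-x_v|\ge\e$ and both differences are at
most $-\e$.

\begin{proposition}\label{prop:pairs}
Let $A\subset[0,1]^3$ be a finite set with no $\e$-convex and no $\e$-concave pair,
where $\e>0$ is small. Then $A=A'\cup A''$, where the $\e$-neighborhood of the points
of $A'$ and the $\e$-neighborhood of the lines of $A''$ both have area $O(\e^{c_0})$.
Here $c_0>0$ is an absolute constant.
\end{proposition}

\begin{proof}
Set $\rho:=\e^{1/10}$. Let $S(u,w)$ be the maximum of $|s_v-s_u|$ over all $v\in A$
such that $|x_v-x_u|\le w$ and $\lambda_v$ meets $\lambda_u$ at an abscissa within $w$
of $x_u$. We allow $v=u$. Fix a maximizer and call it the \emph{partner} of $u$ at
scale $w$.

\step{Nearly parallel lines}
Put into $A''$ all $u$ with $S(u,\rho)<\rho^2$. Consider those whose points lie in one
vertical strip of width $\rho$. If two of their slopes differ by at least $\rho^2$, the
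lines are at least $\rho^3/2$ apart at the center of the strip. So the
$\e$-neighborhood of their lines has area $O(\rho^2)$. All strips together give
$O(\rho)$.

\step{Good boxes}
Set $w_j:=100^{-j}$, and let $T$ be the last $j$ with $w_j\ge\rho$. For each remaining
$u$, the sequence $S(u,w_j)$, $0\le j\le T$, is nonincreasing and lies in $[\rho^2,1]$.
Hence, at least $T/2$ indices $1\le j\le T$ satisfy:
\begin{equation}\label{eq:good}
S(u,100w_j)\le100^8\,S(u,w_j).
\end{equation}
For such $j$, write $w=w_j$ and $S=S(u,w)$. The \emph{good box} of $u$ at index $j$ is:
\[
B:=\{(x,y):\ |x-x_u|\le10w,\ \ |y-\lambda_u(x)|\le10Sw\}.
\]
Suppose $B$ meets a good box $B'$ with data $u',w',S'$, where $w'\le w$. We claim:
\begin{equation}\label{eq:engulf}
S'+|s_{u'}-s_u|\lesssim S,\qquad\text{and hence}\qquad B'\subset CB,
\end{equation}
where $CB$ is a bounded concentric dilate. Of $u'$ and its partner, take the one whose
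slope is farther from $s_u$, say by $S''$. Then $S'\le2S''$. At the abscissa of a common
point of the boxes, its line is within $10Sw+21S'w'$ of $\lambda_u$. If $S''>S$, it
therefore meets $\lambda_u$ within $62w$ of $x_u$. Then $S''\le S(u,100w)$, and
\eqref{eq:good} proves the claim.

\step{Holes}
Let $v_1,v_2$ be $u$ and its partner, in order of increasing slope. Write $x_i$ and
$\lambda_i$ for their abscissas and lines. Say that $v\in A$ \emph{grazes} $B$ if
$\lambda_v$ passes at vertical distance less than $\e$ from the point of $v_1$ or $v_2$.
Set:
\[
H^\pm:=\bigl\{(x,y):\ 2w\le\pm(x-x_u)\le5w,\ \
|y-\tfrac12(\lambda_1+\lambda_2)(x)|\le Sw/4\bigr\}\subset B .
\]
Both regions lie between the two lines, at vertical distance at least $Sw/4\ge\e$ from
each.

Suppose $v$ does not graze $B$ and has its point in $H^+$. The pair $v_1,v$ is not
$\e$-convex, so $\lambda_v\ge\lambda_1+\e$ on $[x_1,x_v]$. The pair $v_2,v$ is not
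$\e$-concave, so $\lambda_v\le\lambda_2-\e$ on $[x_2,x_v]$. Thus
$\lambda_2-\lambda_1\ge2\e$ at $\max(x_1,x_2)$. In the same way, such a point in $H^-$
forces $\lambda_2-\lambda_1\le-2\e$ at $\min(x_1,x_2)$. These two inequalities together
would make $v_1,v_2$ an $\e$-convex or $\e$-concave pair. So one of $H^\pm$ contains only
points of grazing triples. Shrink it about its center by a factor $3$, and call the
result the \emph{hole} $H_B$. Note that $|H_B|\gtrsim|B|$.

\step{Selection}
For $j=1,\dots,T$ in turn, select a maximal disjoint family among the good boxes of
index $j$ of the remaining triples. Then move into $A''$ all triples that graze a
selected box. At most $O(T\rho^{-4})$ boxes are selected. So the area of the neighborhood
of the lines of $A''$ grows by $O(T\e\rho^{-4})=O(\rho)$. Let $A'$ be what remains at
the end.

A hole $H_B$ of index $j$ meets no selected box of index greater than $j+C$. Indeed, by
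\eqref{eq:engulf}, the center of that box would lie in $3H_B$, and its triple would have
been removed. So the holes of the selected boxes have bounded overlap.

\step{Area}
For a selected $B$, let $B^*$ be the union of the good boxes of the same index that meet
$B$. Set $h:=\sum_B\one_{B^*}$. By maximality, $h\ge T/2$ on the $\e$-neighborhood of the
points of $A'$.

Let $\mathcal M$ be the maximal operator of the sets $B^*$. If $B^*$ meets $B_1^*$ and
the index of $B_1$ is at least that of $B$, three uses of \eqref{eq:engulf} give
$B_1^*\subset CB$. So Vitali's covering argument shows that $\mathcal M$ is of weak type
$(1,1)$. By interpolation, its norm on $L^{r'}$ is $O(r)$, where $r\ge2$ and
$1/r+1/r'=1$. For $\phi\ge0$,
\[
\int h\phi\le\sum_B|B^*|\inf_{H_B}\mathcal M\phi
\lesssim\sum_B\int_{H_B}\mathcal M\phi\lesssim r\,\|\phi\|_{r'} .
\]
Hence $\|h\|_r\lesssim r$, and $|\{h\ge T/2\}|\le(Cr/T)^r$. Take $r$ to be a small
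constant multiple of $T$. Since $T\asymp\log(1/\e)$, this gives the required area.
\end{proof}

\section{A polygon with independent parts}\label{sec:polygon}

We carry out the following construction twice: for $n'=1$ and for $n'=n$. Set
$\delta:=n'/m$ and $\ell:=\lceil\log k\rceil$. Choose distinct primes
$q_1,\dots,q_k\in[q,2q]$ and a prime $q_0\in[k^{2\ell},2k^{2\ell}]$. Set:
\[
Q:=Jq_0q_1\cdots q_k .
\]
Then $Q$ is odd, and $n\le q\le Q\le m^{1/1000}$.

\step{Slots and options}
Choose an integer $P$ with $100\delta\le2\pi/(QP)\le200\delta$. Cut the unit circle into
$Q$ equal periods, and each period into $P$ equal \emph{slots}. Index the slots by
$(r,b)$, where $r\in\Z/Q\Z$ and $0\le b<P$.

Let $g_b$ be the motion that places $I$ tangent to the circle at the middle of slot
$(0,b)$, counterclockwise. For $0\le i<n'$, let $\gamma_i$ be the rotation by $2i/m$
about $(0,1)$. For $0\le s<2q$, set:
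\[
g_{b,s,i}:=g_b\,y_{b,s}\,\gamma_i\,y'_{b,s,i}.
\]
Here $y_{b,s}$ is uniform in $B(\delta)$, and $y'_{b,s,i}$ is uniform in the cube of side
$m^{-3}$ about the identity. All these motions are independent.

\emph{Option} $s$ of slot $(0,b)$ is the path that starts at the first endpoint of the
slot, runs along the segments $g_{b,s,i}I$ in order, and ends at the second endpoint. We
call these segments \emph{edges}, and the straight pieces joining them
\emph{connectors}. The options of slot $(r,b)$ are obtained by rotating through
$2\pi r/Q$.

Any choice of one option per slot gives a convex polygon. To see this, let
$\beta\ge50\delta$ be half the angle of a slot. In the frame $g_b$, the edges have slopes
at most $4\delta$ in absolute value. The first and last connectors have slopes of
absolute value between $0.4\beta$ and $0.6\beta$. Between the edges, the turns are
$1/m+O(m^{-2})$.

Index the edges of all options by $\iota=(r,b,s,i)$. Edge $\iota$ is $g_\iota I$, with
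midpoint $z_\iota$ and normal $\nn_\iota$. The $Q$ edges with a given $(b,s,i)$ form an
\emph{orbit}. Set $\av_\iota:=(\nn_\iota,\langle\nn_\iota,z_\iota\rangle)\in\R^3$. For
orbits $o,o'$, possibly equal, set:
\[
\Sigma_{oo'}:=\bigl\{\omega\av_\iota+\omega'\av_{\iota'}:\ \iota\in o,\ \iota'\in o',\
\iota\ne\iota',\ \ \tfrac1{100}\le|\omega|,|\omega'|\le1\bigr\}.
\]

\step{Small dilations}
For a motion $g=(z,\theta)$, write $g^\sigma:=((1+\sigma)z,\theta)$. Let $\sigma$ be
random, with density $R^{0.8}|\varphi(R^{0.8}\sigma)|^2$. Here $\varphi$ is a fixed
Schwartz function with $\|\varphi\|_2=1$ and
$\operatorname{supp}\widehat\varphi\subset[-1,1]$. The event $|\sigma|>R^{-0.7}$ has
probability $O(R^{-100})$. Discarding it changes each expectation below by a negligible
amount.

\begin{lemma}\label{lem:generic}
The options can be fixed so that:
\begin{enumerate}
\item[(a)] Each edge makes an angle at least $m^{-10}$ with every other edge and every
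connector.
\item[(b)] Each point of $\R^3$ is within $m^{-300}$ of $\Sigma_{oo'}$ for at most $78$
unordered pairs $o,o'$.
\item[(c)] For each $R$ of the level, and for $\sigma$ outside a set of probability
$1/R$, every family $(g^\sigma_{b,s,i})_{s<2q}$ satisfies the conclusion of
Lemma~\ref{lem:sample}.
\end{enumerate}
\end{lemma}

\begin{proof}
Each property holds with probability $1-o(1)$. For (c), use Lemma~\ref{lem:sample} and
Markov's inequality.

There are at most $m^2$ segments in all. Two edges of one orbit make an angle at least
$\pi/Q$, since $Q$ is odd. Any other pair in (a) fails with probability $O(m^{-7})$. For
two edges, vary the angle of one $y'$. For an edge and a connector, vary the translation
part of a $y'$ that moves one end of the connector.

For (b), put $\e:=2m^{-300}$. Fix $\zeta\in\R^3$ with $|\zeta|\le10$, and fix edges
$\iota\in o$, $\iota'\in o'$. Condition on everything except the motion $y'$ of $o$. Then
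the angle of $\nn_\iota$ and the number $h:=\langle\nn_\iota,z_\iota\rangle$ have joint
density $O(m^6)$. Consider the event that the edges make an angle at least $m^{-10}$ and
$|\zeta-\omega\av_\iota-\omega'\av_{\iota'}|\le\e$ for some admissible $\omega,\omega'$.

If $o\ne o'$, this event forces $|\zeta\times\av_{\iota'}|\gtrsim m^{-10}$. It then puts
$\av_\iota$ within $O(\e m^{10})$ of a fixed plane through the origin. If $o=o'$, let
$2\alpha$ be the fixed angle between the normals, and let $\nn$ bisect them. The vector
$(h\nn,-\cos\alpha)$ is orthogonal to $\av_\iota$ and $\av_{\iota'}$. So:
\[
|h\langle\nn,(\zeta_1,\zeta_2)\rangle-\zeta_3\cos\alpha|\lesssim\e,\qquad
|(\zeta_1,\zeta_2)|\gtrsim m^{-10}.
\]
In both cases, the conditional probability is $O(m^6\sqrt{\e m^{10}})=O(m^{-139})$.

Twelve orbits form only $78$ unordered pairs. So from $79$ pairs we can pick seven in
succession, each containing an orbit absent from the earlier ones. For these seven, the
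conditional bounds multiply. Sum over the choices of edges and over an $\e/2$-net of
points $\zeta$. The probability that (a) holds and (b) fails is
$O(m^{900}(m^4m^{-139})^7)=o(1)$.
\end{proof}

\step{Classes}
Choose functions $c_b\colon\Z/q_0\Z\to\{1,\dots,k\}$ as follows. For all $h\le\ell$, all
distinct $b_1,\dots,b_h$, all residues $r_1,\dots,r_h$, and all $j$, we require:
\begin{equation}\label{eq:hash}
\mathbb P_{u_0}\bigl(c_{b_1}(r_1+u_0)=\dots=c_{b_h}(r_h+u_0)=j\bigr)\le2k^{-h},
\end{equation}
where $u_0$ is uniform modulo $q_0$. Random functions work. There are at most $m^{3\ell}$
conditions, and by Chernoff's bound each fails with probability at most
$\exp(-k^\ell/3)$.

For $u\in\Z/Q\Z$, write $u_j:=u\bmod q_j$. Assign slot $(r,b)$ to the \emph{class}
$j:=c_b(r+u_0)$, and give it the option $(r+u_j)\bmod q_j$. Call the resulting closed
polygonal path $\Pi_u$. It has $QPn'\asymp m$ edges.

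All the $\Pi_u$ are rotations of $\Pi_0$. By the Chinese remainder theorem,
$u_0,\dots,u_k$ can be chosen independently. Once $u_0$ is fixed, the part of $\Pi_u$ in
class $j$ depends only on $u_j$. Each edge in a slot of this class appears for at most
one value of $u_j$.

The polygon $\Pi_0$ consists of $J$ congruent arcs. We put one of them on the list. By
Lemma~\ref{lem:flux}(c), for $|\sigma|\le R^{-0.7}$:
\begin{equation}\label{eq:polygon}
\max_u\bigl|\Fl\bigl(g((1+\sigma)\Pi_u)\bigr)\bigr|\le C+\mathrm{err}(g),
\qquad\|\mathrm{err}\|_2\ \text{is negligible}.
\end{equation}

\step{Crowding}
Condition \eqref{eq:hash} says nothing about slots with the same $b$. We now choose the
scale so that such slots rarely matter at the same time. For the rest of this section, we
return to the unit torus. Set:
\[
\mathcal K(y):=R^{1.9}\bigl(1+R^{0.9}|y_1|+R|y_2|\bigr)^{-10},\qquad
(\mathcal K\phi)(g):=\int\phi\bigl(g\cdot(y,0)\bigr)\,\mathcal K(y)\,dy .
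\]
Let $e^*(g)$ be the maximum of $|\Fl(gI')|$ over subsegments $I'\subset I$. Given $g$,
$\sigma$, $t$, call edge $\iota$ \emph{large} if $\mathcal Ke^*>m^{-1/100}$ at the flag
$g\,g_\iota^{\,t(1+\sigma)-1}$. Call $b$ \emph{crowded} if three different slots $(r,b)$
have a large edge among their options.

\begin{lemma}\label{lem:crowd}
There is $t\in[1/4,1/2]$ such that, for both values of $n'$, the expected number of
crowded $b$ is at most $m^{-1/3}$. The expectation is over $g$ and $\sigma$.
\end{lemma}

\begin{proof}
Decompose $I'$ into dyadic pieces of $I$, down to length $R^{-10}$. At most two pieces of
each length occur. Bound the largest flux in each generation by the $\ell^2$ sum, and
apply Lemma~\ref{lem:flux}(a). This gives $\|e^*(\cdot,\theta)\|_2\lesssim m^{-1/2}\log R$
for every $\theta$. So for each direction, the set where $\mathcal Ke^*>m^{-1/100}$ has
measure at most $m^{-0.97}$.

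Take three edges in different slots with the same $b$. Their midpoints $z_1,z_2,z_3$ lie
within $O(\delta)$ of three vertices of a regular $Q$-gon. So they span a triangle of
area $\gtrsim Q^{-3}$. The Loomis--Whitney inequality \cite{LW} bounds a volume in $\R^3$
by the square root of the product of the areas of its coordinate projections. Apply it in
the basis $(-z_i,1)$. For periodic sets $A_i$, we get:
\[
\bigl|\{(x,t)\in[0,1]^3:\ x+tz_i\in A_i\ \ \forall i\}\bigr|
\lesssim Q^{3/2}\bigl(|A_1||A_2||A_3|\bigr)^{1/2}.
\]
The same holds after rotating the $z_i$. There are at most $m(2Qqn)^3$ triples. So the
expected number of crowded $b$, averaged over $t$, is $O(m^{-0.4})$.
\end{proof}

\section{Energy that is spread out}\label{sec:light}

From now on, $t$ is fixed and the plane is enlarged by $1/t$. Keep the notation of
\S\,\ref{sec:polygon}.

\begin{proposition}\label{prop:light}
Let $v=\chi\tilde d$ be tame, with $0\le\chi\le1$. Let $n'\in\{1,n\}$ and $\delta=n'/m$.
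Assume that the mean of $v^2$ over each set $gB(20\delta)$ is $O(1/(p^2n'))$. Then:
\[
\mathcal E:=m\,\E\,\tilde d\,v\lesssim1/k .
\]
\end{proposition}

\begin{proof}
Note that $m\,\E\,v^2\le\mathcal E\lesssim1$. Expectations below include $g$ and $\sigma$,
unless a subscript says otherwise.

\step{The test function}
For each $\theta$, apply a smooth even multiplier to $v(\cdot,\theta)$. Let it be
supported in $R/64\le|\xi|\le R/2$, within angle $R^{-0.1}$ of the normal to the flag. Let
it equal $1$ on $R/32\le|\xi|\le R/4$, within half that angle. Call the result $\bar v$,
and set:
\[
v'(g):=\bar v(g\tau^{-1})-\bar v(g\tau),\qquad v_\iota:=v'(g\,g_\iota^\sigma).
\]
Then $|v'|\lesssim\mathcal K|v|$, so $|v'|\lesssim1$ and $v'^2\lesssim\mathcal K(v^2)$. If
$\iota$ is not large, then $|v_\iota|\lesssim m^{-1/100}$. By Lemma~\ref{lem:flux}(b),
$\E\,ev'=\E\,d\bar v$ equals $\mathcal E/m$ up to a negligible error.

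\step{Pairing}
Fix $u_0$. Let $Z_j(u_j)$ be the flux through the part of $g((1+\sigma)\Pi_u)$ in class
$j$. Let $V_j(u_j)$ be the sum of $v_\iota$ over the edges of that part. Since the $u_j$
vary independently, \eqref{eq:polygon} gives:
\begin{equation}\label{eq:osc}
\sum_{j=1}^k\Bigl(\max_{u_j}Z_j-\min_{u_j}Z_j\Bigr)\le2C+2\,\mathrm{err}.
\end{equation}
By Lemma~\ref{lem:flux}(a), the flux through the dilated edge $\iota$ equals
$e_\iota:=e(gg_\iota^\sigma)$ up to a negligible error in $L^2$. By
Lemmas~\ref{lem:flux}(b) and \ref{lem:generic}(a), the flux through any other segment has
negligible correlation with $v_\iota$. Hence, up to a negligible error,
\[
\E\sum_j\E_{u_j}\bigl[(Z_j-\E_{u_j}Z_j)\,V_j\bigr]
\ge\Bigl(1-\frac1q\Bigr)QPn'\,\frac{\mathcal E}m\gtrsim\mathcal E .
\]
Set $W_j:=\E_{u_j}V_j^2$. Apply \eqref{eq:osc} and average over $u_0$:
\begin{equation}\label{eq:master}
\mathcal E^2\lesssim\E\,\E_{u_0}\max_jW_j+k^{-2}.
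\end{equation}
Let $W_j^{\mathrm{diag}}$ be the part of $W_j$ that comes from the squares $v_\iota^2$. We
first show that the rest of $W_j$ is small. This needs two fourth moment bounds.

\step{Fourth moments along the polygon}
For each $u$, we claim:
\begin{equation}\label{eq:square}
\E\Bigl(\sum_{\iota\in\Pi_u}v_\iota^2\Bigr)^2\lesssim1 .
\end{equation}
The terms $v_\iota^4$ contribute $O(1)$. For the others, fix $\sigma$ and the angle of
$g$, and view everything as a function of the position $x$. Set
$\phi_\iota:=\min(e_\iota^2,1)$. Up to a negligible error, $v_\iota^2$ is at most a
constant times an average of translates of $\phi_\iota$ by vectors of length at most
$R^{-0.8}$.

Let $\iota\ne\iota'$ and $|y|\le2R^{-0.8}$. Write $y$ as a sum of two vectors parallel to
the two edges. They have length $O(m^{10}R^{-0.8})$. By Lemma~\ref{lem:flux}(a), sliding
an edge that far along itself changes its flux negligibly in $L^2$. So
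$\E_x\,\phi_\iota(x)\phi_{\iota'}(x+y)$ is independent of $y$, up to a negligible error.

Let $\Theta\ge0$ be a Schwartz bump of integral one at scale $R^{-0.9}$, with
$\widehat\Theta$ supported in $|\xi|\le R^{0.9}$. Up to a negligible error, we have shown:
\[
\E_x\,v_\iota^2v_{\iota'}^2\lesssim\E_x\,\phi_\iota\cdot(\Theta*\phi_{\iota'}).
\]
Now let $Z:=\sum_jZ_j$. Multiply $e_\iota$ by the flux through any other segment of the
polygon. Up to a negligible error in $L^1$, the product has only frequencies
$|\xi|\gtrsim m^{-10}R$. Convolution with $\Theta$ kills these. Hence, up to negligible
errors in $L^1$,
\[
\sum_{\iota'\in\Pi_u}\Theta*\phi_{\iota'}\le\Theta*Z^2\lesssim1 .
\]
Since $\sum_{\iota\in\Pi_u}\E\,\phi_\iota\lesssim1$, this proves \eqref{eq:square}.

\step{Fourth moments along orbits}
Set $T_o:=\sum_{\iota\in o}|v_\iota|$. If the index $b$ of $o$ is not crowded, then $o$
has at most two large edges. In that case,
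\[
T_o^4\lesssim\sum_{\iota\in o}v_\iota^4+Q^3m^{-1/50}\sum_{\iota\in o}v_\iota^2
\lesssim\sum_{\iota\in o}v_\iota^2 .
\]
Otherwise, use $T_o^4\lesssim Q^4$. There are $O(qm)$ edges, and $2qn'$ orbits for each
$b$. By Lemma~\ref{lem:crowd},
\begin{equation}\label{eq:orbit}
\sum_o\E\,T_o^4\lesssim q .
\end{equation}

\step{Cross terms}
For each unordered pair $o,o'$, let $H_{oo'}$ be any linear combination of the products
$v_\iota v_{\iota'}$ with $\iota\in o$, $\iota'\in o'$, $\iota\ne\iota'$. Then:
\begin{equation}\label{eq:orth}
\E\Bigl(\sum H_{oo'}\Bigr)^2\lesssim\sum\E\,H_{oo'}^2 .
\end{equation}
Indeed, fix the angle of $g$ and rotate the coordinates with it. As a function of
$(x,\sigma)$, $v_\iota$ has frequencies:
\[
(\xi,\langle\xi,z_\iota\rangle)=R\,\omega\av_\iota+O(R^{0.9}),\qquad
\tfrac1{100}\le|\omega|\le1 .
\]
So $\varphi(R^{0.8}\sigma)H_{oo'}$ has Fourier support within $O(R^{0.9})$ of
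$R\Sigma_{oo'}$. By Lemma~\ref{lem:generic}(b), these supports have bounded overlap.
Plancherel's theorem gives \eqref{eq:orth}.

Fix $u_0$ and $j$. Let $a,a'$ be independent uniform values of $u_j$. Let $X_o(a)$ be the
part of $V_j(a)$ that comes from $o$. Each edge appears for at most one $a$, so
$\sum_a|X_o(a)|\le T_o$. Apply \eqref{eq:orth} to $W_j-W_j^{\mathrm{diag}}$. Here
$|H_{oo}|\le T_o^2/q$, so the pairs $o=o'$ contribute $O(1/q)$ by \eqref{eq:orbit}. The
other pairs contribute at most a constant times:
\[
\E\sum_{o,o'}\bigl(\E_aX_o(a)X_{o'}(a)\bigr)^2
=\E_{a,a'}\,\E\Bigl(\sum_oX_o(a)X_o(a')\Bigr)^2 .
\]
For $a\ne a'$, use \eqref{eq:orth} again. These terms total
$O(q^{-2}\sum_o\E\,T_o^4)$. For $a=a'$, first split off the squares $v_\iota^2$ and bound
them by \eqref{eq:square}. Then use \eqref{eq:orth} on the rest. These terms total
$O(q^{-1}+q^{-2}\sum_o\E\,T_o^4)$. Thus $\E(W_j-W_j^{\mathrm{diag}})^2\lesssim1/q$, and:
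\begin{equation}\label{eq:cross}
\E\max_j|W_j-W_j^{\mathrm{diag}}|\lesssim k/\sqrt q\le k^{-2}.
\end{equation}

\step{Diagonal terms}
The following weights do not depend on $u_0$:
\[
w_{r,b}:=\frac1q\sum_{s<2q}\ \sum_{i<n'}v_{(r,b,s,i)}^2,\qquad
w_b:=\sum_rw_{r,b},\qquad w:=\sum_bw_b .
\]
We have $\E\,w\lesssim\mathcal E$. Also, $W_j^{\mathrm{diag}}$ is at most the total weight
of the slots in class $j$.

The law from which $g_{b,s,i}^\sigma$ was drawn is supported in $g_b^\sigma B(10\delta)$.
Its density is at most a constant times the uniform one. By hypothesis, the mean of $v'^2$
under any left translate of this law is $O(1/(p^2n'))$. Apply
Lemma~\ref{lem:generic}(c) to $v'^2$, and sum over $i$. We get
$w_{r,b}\le C'/p^2+\eta_{r,b}$, where $\eta_{r,b}\ge0$ and:
\[
\sum_{r,b}\E\,\eta_{r,b}^2\lesssim nk^2/q .
\]
If $b$ is not crowded, then $w_b\le2\max_rw_{r,b}+O(Qnm^{-1/50})$. Set
$\omega:=10C'/p^2$. If in addition $w_b>\omega$, it follows that
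$w_b\lesssim p^2\max_r\eta_{r,b}^2$. If $b$ is crowded, use $w_b\lesssim Qn$. Therefore:
\begin{equation}\label{eq:bad}
\E\sum_bw_b\one_{\{w_b>\omega\}}\lesssim p^2nk^2/q+Qnm^{-1/3}\lesssim k^{-2}.
\end{equation}
For $b$ with $w_b\le\omega$, let $Y_{b,j}$ be the part of $w_b$ that lies in class $j$.
Expand the $\ell$-th power of $\sum_bY_{b,j}$. Bound each repeated factor by $\omega$, and
apply \eqref{eq:hash} to the distinct ones. This gives:
\[
\E_{u_0}\Bigl(\sum_bY_{b,j}\Bigr)^\ell\le2\Bigl(\frac wk+\ell\omega\Bigr)^\ell .
\]
Sum over $j$ and take $\ell$-th roots. Since $k^{1/\ell}\lesssim1$ and
$\ell\omega\lesssim k^{-2}$, we obtain, with \eqref{eq:bad}:
\begin{equation}\label{eq:diag}
\E\,\E_{u_0}\max_jW_j^{\mathrm{diag}}\lesssim\mathcal E/k+k^{-2}.
\end{equation}
By \eqref{eq:master}, \eqref{eq:cross}, and \eqref{eq:diag}, we have
$\mathcal E^2\lesssim\mathcal E/k+k^{-2}$. Hence $\mathcal E\lesssim1/k$.
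\end{proof}

\section{Energy that is concentrated}\label{sec:heavy}

In this section, we finish the list of arcs and prove the following.

\begin{proposition}\label{prop:area}
There is a set $G_0\subset G$ such that:
\[
m\,\E\,d^2\one_{G\setminus G_0}\lesssim1/k,
\]
and such that the $R^{-1/2}$-neighborhood of $\bigcup_{g\in G_0}gI$ has area $O(1/k)$.
\end{proposition}

Set $\delta:=n/m$. The \emph{standard box} is the set of motions
$((\delta x,\delta^2y),\delta s)$ with $(x,y,s)\in[0,1)^3$. We use these normalized
coordinates. In them, an edge has horizontal extent at most $1/n$ and slope
$s+O(\delta^2)$. Cut the standard box into $n^3$ \emph{cells} of side $1/n$. Set
$\e:=1000/n$.

\step{Chains}
A sequence of motions $h_1,\dots,h_p$ is a \emph{chain} if the path through
$h_1I,\dots,h_pI$ has the following properties. It turns left by at least $m^{-10}$ at
each vertex. Its connectors have length at least $1/(2m)$. Its length and total turn are
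at most $3\delta$. We use two kinds of chains.

First, place $n+1$ copies of $I$ tangent to a circle of radius $m^3$, at arc spacing
$2/m$, starting with $I$ itself and bending left. Call the corresponding motions
$\bar h_0,\dots,\bar h_n$. Any $p$ of them form a chain.

Second, let $B'$ be the set of motions with normalized coordinates in $[-10/n,10/n]^3$.
Fix a sample $Y$ of $q$ elements of $B'$ that satisfies Lemma~\ref{lem:sample} for the
uniform law. Take cell centers $g_1,\dots,g_p$, ordered from left to right, such that all
consecutive pairs are $\e$-convex. Then $g_1y_1,\dots,g_py_p$ is a chain for all
$y_i\in Y$. Indeed, the margin $\e$ absorbs the displacements, and each turn is at least
$1/(2m)$. If all consecutive pairs are $\e$-concave, we get a chain by reversing the order
and adding $\pi$ to each angle.

Each chain yields $2^p$ arcs. At each end of a connector, insert a new vertex at distance
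$R^{-1/2}$ from the edge, in the direction that halves the turn. Then replace each $h_iI$
by $h_i\tau^{\pm1}I$, keeping the new vertices fixed. The angles change by $O(R^{-1/2})$,
so the path still turns left. We list all these arcs. Their number is at most:
\[
2^p\bigl((n+1)^p+2(n^3q)^p\bigr)\le q^{2p}.
\]

\begin{proof}[Proof of Proposition~\ref{prop:area}]
Set $F:=(|\tilde d|-1/p)_+$. Subtract the fluxes through two arcs that come from one chain
and have opposite signs. The fixed connectors cancel. The pieces of length
$O(R^{-1/2})$ are negligible in $L^2$. What remains is $\sum_i\pm d(gh_i)$. By
Lemma~\ref{lem:flux}(c), $\sum_i|d(gh_i)|<1$ outside a set of negligible measure. Hence,
outside one such set:
\begin{equation}\label{eq:nochain}
\min_{i\le p}F(gh_i)=0\qquad\text{for every listed chain.}
\end{equation}

\step{Small values}
Let $v$ be $d$ truncated to $[-1/p,1/p]$. Then $\tilde d^2\le\tilde dv+F$. By
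Proposition~\ref{prop:light} with $n'=1$, we have $m\,\E\,\tilde dv\lesssim1/k$. So on any
set of flags, it suffices to bound the integral of $F$.

\step{Light boxes}
Cut the circle of directions into intervals of length $\delta$, the last one possibly
overlapping the first. For each interval, tile the plane by $\delta\times\delta^2$
rectangles aligned with its first direction. Keep those that meet a fixed fundamental
square. This covers $G$ by left translates of the standard box, which we call
\emph{boxes}. Each set $gB(20\delta)$ meets $O(1)$ boxes.

A box is \emph{light} if the mean of $\tilde d^2$ on it is at most $1/(p^2n)$. Otherwise it
is \emph{heavy}. Apply Proposition~\ref{prop:light} with $n'=n$, where $\chi$ is the
indicator of the union of the light boxes. It shows that this union contributes $O(1/k)$
to $m\,\E\,\tilde d^2$. Each box has measure $\asymp\delta^4$. By \eqref{eq:energy},
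\begin{equation}\label{eq:count}
\#\{\text{heavy boxes}\}\lesssim p^2\delta^{-3}.
\end{equation}

\step{Occupied cells}
Fix a heavy box, and identify it with the standard box. A cell is \emph{occupied} if the
mean of $F$ on it is at least $n^{-2}$. We claim that no $p$ occupied cells have centers
$g_1,\dots,g_p$ that generate a chain of the second kind.

Suppose they do. Let $F_i$ be $F$ restricted to the $i$-th cell. Let $g$ range over the
motions with normalized coordinates in $[-1/n,1/n]^3$. These form a set of measure
$\mu\asymp\delta^4/n^3$. For each such $g$, the set $gg_iB'$ contains the $i$-th cell. So
the mean of $F_i$ on it is $\gtrsim n^{-2}$. By the choice of $Y$ and Chebyshev's
inequality, the set of such $g$ for which $F_i$ vanishes on $gg_iY$ has measure:
\[
O\bigl(n^4(k^2\mu/q+R^{-2})\bigr)\le\frac{\mu}{2p}.
\]
Thus for half of these $g$, we can choose $y_i\in Y$ with $F(gg_iy_i)>0$ for all $i$. This
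contradicts \eqref{eq:nochain}. In the concave case, recall that $F$ is unchanged when
$\pi$ is added to the angle.

Label each occupied center by two numbers. The first is the length of the longest
left-to-right sequence of occupied centers that ends there and has $\e$-convex consecutive
pairs. The second is its concave analogue. There are fewer than $p^2$ labels. Centers with
the same label form no $\e$-convex or $\e$-concave pair. Apply
Proposition~\ref{prop:pairs} to each label. Put the cells of the sets $A'$ into $G_0$.

The neighborhood of their edges has normalized area $O(p^2n^{-c_0})$. By
\eqref{eq:count}, all heavy boxes together give area $O(p^4n^{-c_0})$. This is $O(1/k)$
when $C_1$ is large.

\step{The remaining cells}
Consider the cells of the sets $A''$. Each of their flags has the form $g\bar h_i$, where
$g$ has normalized abscissa $O(1/n)$ and its line is within $\e$ of a line of some $A''$.
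These $g$ form a set of measure $O(p^2n^{-c_0}\delta^4/n)$. By \eqref{eq:nochain},
$\sum_iF(g\bar h_i)\le p$ outside a set of negligible measure. So the integral of $F$ over
these cells is $O(p^3n^{-c_0}\delta^4/n)$. The unoccupied cells add $O(\delta^4n^{-2})$.
Multiply by $m$ and by the number of heavy boxes. The total is:
\[
O\bigl(p^5n^{-c_0}+p^2n^{-1}\bigr)=O(1/k).
\]
With the second part of \eqref{eq:energy}, this proves the proposition.
\end{proof}

\section{Point sets}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
We recover $f$ from $d$. Let $\psi$ be a smooth radial cutoff at scale $R$, equal to $1$ on
$R/32\le|\xi|\le R/4$ and supported in $R/64\le|\xi|\le R/3$. Define an operator $A$ from
functions on the torus to functions on $G$. It first applies the multiplier $\psi$, and
then forms the difference of fluxes that defines $d$. Thus $Af=d$.

The operator $A^*A$ is a Fourier multiplier $\psi^2\kappa$. With $r=|\xi|$,
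\[
\kappa(\xi)=\frac1{2\pi}\int_0^{2\pi}
\frac{\cos^2\theta\,\sin^2(2\pi r\cos\theta/R)}{\pi^2r^2}\cdot
\frac{\sin^2(\pi r\sin\theta/m)}{(\pi r\sin\theta)^2}\,d\theta .
\]
The last factor is a Fej\'er kernel. Near each zero of $\sin\theta$, it has width $O(m/R)$
and mass asymptotic to $1/(mr)$. So on the support of $\psi$:
\[
m\kappa=\kappa_0\bigl(1+O(R^{-1/2})\bigr),\qquad
\kappa_0(\xi):=\frac{\sin^2(2\pi r/R)}{\pi^3r^3}\asymp R^{-3}.
\]
Let $L$ be $A^*$ followed by the multiplier $m/\kappa_0$. Then:
\[
\|L\|_{L^2\to L^2}\lesssim\sqrt m\,R^{3/2},\qquad\|f-Ld\|_2\lesssim R .
\]
Let $\Omega$ be the neighborhood in Proposition~\ref{prop:area}. The function
$L(d\one_{G_0})$ is the convolution of a vector-valued measure with a kernel. The measure
lies on the segments $g\tau^{\pm1}I$, $g\in G_0$. The kernel decays rapidly at scale $1/R$.
Hence $L(d\one_{G_0})=O(1)$ outside $\Omega$. By Cauchy--Schwarz,
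\[
\|f\|_1\lesssim|\Omega|^{1/2}\|f\|_2+\|L(d\one_{G\setminus G_0})\|_2+R
\lesssim R^{3/2}/\sqrt k .
\]
This is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be a set of $N$ points in the unit torus. Set:
\[
\nu:=\sum_{x\in X}\delta_x-N\,dx .
\]
Let $R$ be the least power of two above $M\sqrt N$, where $M$ is a large constant. Remove
the discs of radius $\sqrt M/R$ about the points of $X$. Their total area is at most
$\pi/M$. On the rest of the torus, $\sum_x\delta_x*\Phi_R$ has $L^1$ norm at most
$N\int_{|y|>\sqrt M}|\Phi|$. So for large $M$:
\[
\|\nu*\Phi_R\|_1\ge N/2 .
\]
Let $R_0$ be a fixed power of two beyond which Theorem~\ref{thm:measure} applies. A
sufficiently small copy $K'$ has $\widehat{\one_{K'}}(\xi)\ne0$ for all $|\xi|\le R_0$.
Since $|\nu(K'+y)|\le D(\nu)$ for all $y$, we get $\|\nu*\Phi_{R_0}\|_1\lesssim D(\nu)$.
Add the bounds of Theorem~\ref{thm:measure} for $2R_0,4R_0,\dots,R$. They grow
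geometrically, so:
\[
N\lesssim N^{3/4}\,\frac{(\log\log N)^3}{\sqrt{\log N}}\,D(\nu).
\]
Since $X$ was arbitrary, this is the stated bound for $D_K(N)$.
\end{proof}

\end{document}
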